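\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}
\usepackage[parfill]{parskip}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\D}{\mathscr{D}}
\newcommand{\M}{\mathscr{M}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\ua}{\mathbin{\underline{\ast}}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\ov}{\overline}
\newcommand{\tp}{\mathrm{top}}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Irrep}{Irrep}
\DeclareMathOperator{\CS}{CS}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Tr}{Tr}
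\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\val}{val}
\title{Character sheaves on affine algebraic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
\noindent Let $G$ be an affine algebraic group over $\ov{\mathbb F}_q$ with a Frobenius map $F$. We attach to $G$ a canonical set of simple equivariant perverse sheaves. It is divided into finite $\LL$-packets, and each packet is the set of simple objects of a modular category. We prove that Shintani descent for $G$ is periodic, so that almost characters exist, and that the matrix relating them to the irreducible characters is block diagonal with crossed S-matrices as blocks. Each almost character is the trace function of a virtual complex whose leading term is one of our sheaves. These results extend theorems of Deshpande on neutrally solvable groups. For connected reductive $G$ they imply that the characteristic functions of Lusztig's character sheaves are almost characters in the sense of Shintani descent, with no condition on the centre or the characteristic.
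\end{abstract}

\tableofcontents

\section{Introduction}
Character sheaves were constructed by Lusztig \cite{L1} for reductive groups, by Boyarchenko and Drinfeld \cite{BD} for unipotent groups, and by Deshpande \cite{De1} for groups with solvable neutral component. In the last setting Deshpande attached a modular category to each $\LL$-packet and used it to describe irreducible characters and Shintani descent. He conjectured that such a theory exists for every algebraic group \cite[Conj.~1.5]{De1}. The later constructions known to us concern special families, such as quotients of parahoric subgroups \cite{BC,Y}. Here we treat all affine groups over $\ov{\mathbb F}_q$. Remark~\ref{r:short} lists the respects in which we prove less than the conjecture asks.

Let $G$ be a possibly disconnected algebraic group of dimension $n$ over $\ov{\mathbb F}_q$, with an $\mathbb F_q$-Frobenius $F$. Fix a prime $\ell\nmid q$ and an isomorphism $\ov\Q_\ell\cong\mathbb C$. We follow the conventions of \cite{De1}, including the passage to perfectizations. In particular $\Irrep(G,F)$ is the set of irreducible representations of all pure inner forms of $G^F$, and $\Fun([G],F)$ is the Hermitian space of class functions on these forms. We identify $x\in\Irrep(G,F)$ with an equivariant local system on the coset $GF$, and write $\chi_x$ for its character. The trace function over $\mathbb F_{q^m}$ of a Weil complex $C$ is $T_{C,m}$. We shift the perverse $t$-structure by $n$, so that local systems in degree $0$ are perverse.

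\begin{thm}\label{t:1}
Let $G$ be affine. There is a set $\CS(G)$ of simple equivariant perverse sheaves on $G$, independent of $F$, with the following properties.\\
(i) It is a disjoint union of finite non-empty sets $\CS_L$, the $\LL$-packets.\\
(ii) The direct sums of elements of $\CS_L$ form a modular category $\M_L$ under truncated convolution. Its spherical structure is positive and its dimension $D_L$ is an integer.\\
(iii) Automorphisms of $G$ and Frobenius maps permute the packets and induce braided equivalences of the categories $\M_L$.
\end{thm}

\begin{thm}\label{t:2}
Let $G$ be affine.\\
(i) The condition $x*y\ne0$ is an equivalence relation on $\Irrep(G,F)$. Its classes $\Irrep_L(G,F)$ are indexed by the $F$-stable packets $L$.\\
(ii) For such $L$, the set $\Irrep_L(G,F)$ is the set of simple objects of the invertible $\M_L$-module category attached to $F$. Let $S(C,x)$, $C\in\CS_L^F$, be the crossed S-matrix. The functions
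\[\ff_C=(-1)^{w}D_L^{-1/2}\sum_{x\in\Irrep_L(G,F)}S(C,x)\chi_x\]
form an orthonormal basis of the span of these $\chi_x$. Here $w$ is an integer attached to $L$.\\
(iii) Give $C\in\CS_L^F$ a Weil structure of weight $0$, and let $\ff_{C,m}$ be the function in (ii) for $F^m$. Then $\|T_{C,m}-\ff_{C,m}\|\to0$ as $m\to\infty$.\\
(iv) There is a class $\wt C=C+(\text{perverse sheaves of negative weight})$ in the Grothendieck group of equivariant Weil complexes such that, for every $m\ge1$, $T_{\wt C,m}$ equals $\ff_{C,m}$ up to a scalar of modulus $1$.
\end{thm}

\begin{thm}\label{t:3}
Let $G$ be any algebraic group.\\
(i) There is $m_0\geq 1$ such that, up to scalars, the $m$-th Shintani basis of $\Fun([G],F)$ depends only on $m$ modulo $m_0$. For $m_0\mid m$ its elements are called almost characters.\\
(ii) Almost characters are eigenvectors of Asai's twisting operator.\\
(iii) If $G$ is affine, Shintani descent respects $\LL$-packets, and the almost characters are the functions $\ff_C$, $C\in\CS(G)^F$, up to scalars.
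\end{thm}

\begin{cor}\label{c:red}
If $G$ is connected reductive, then $\CS(G)$ is Lusztig's set of character sheaves and $\wt C=C$. So the characteristic functions of the $F$-stable character sheaves are, up to scalars, the almost characters.
\end{cor}

Shoji \cite{Sh1} proved the existence of almost characters and Theorem~\ref{t:3}(ii) for connected groups satisfying further hypotheses. Deshpande \cite{De1,De2} proved Theorem~\ref{t:3} for neutrally solvable groups. Shoji \cite{Sh2,Sh3} proved the last assertion of Corollary~\ref{c:red} for groups with connected centre and for $SL_n$, under restrictions on the characteristic. We do not compare $S(C,x)$ with Lusztig's explicit Fourier matrices.

\begin{rk}\label{r:short}
We work only over $\ov{\mathbb F}_q$, and in Theorems~\ref{t:1} and~\ref{t:2} only with affine groups. We do not characterize $\CS(G)$ in terms of the braided triangulated category $\D_G(G)$ alone. We do not show that the scalars in Theorem~\ref{t:3} are roots of unity, that $D_L$ is a square, or that $\wt C$ has a representative with only scalar endomorphisms. In general $\wt C\ne C$, and this cannot be avoided (\S\ref{s:ex}).
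\end{rk}

Unlike \cite{BD,De1}, we do not use idempotents or admissible pairs. We begin with the convolution of representations and obtain the sheaves from it. Truncated convolution is an idea of Lusztig \cite{L3}, and the formalism of \S\ref{s:pre} is that of \cite{De2,De3}. In \S\ref{s:sh} we prove Theorem~\ref{t:3}(i),(ii). In \S\ref{s:betti} we bound Betti numbers of Lang local systems. These bounds give a vanishing theorem and the $\LL$-packets in \S\ref{s:L}. We construct $\M_L$ in \S\ref{s:M}, using a result on unit objects proved in Appendix~\ref{a:unit}. The proofs are completed in \S\ref{s:rel}.

\section{Preliminary constructions}\label{s:pre}
\subsection{Convolution on the cosets}
Let $\D_a=\D_G(GF^a)$, where $GF^a\subset G\rtimes\langle F\rangle$; its objects have \emph{degree} $a$. Convolution with compact supports maps $\D_a\times\D_b$ to $\D_{a+b}$, and there is a crossed braiding $A*B\cong F^a(B)*A$ for $A\in\D_a$ \cite[\S2]{De2}.

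For $a\neq0$ the orbits in $GF^a$ are open and the stabilizers $G^t$ are finite. Every object of $\D_a$ is then a direct sum of shifts of irreducible equivariant local systems. Let $\Irr_a$ be the finite set of these local systems and $\Irr=\coprod_{a\ne0}\Irr_a$. Thus $\Irr_m=\Irrep(G,F^m)$ for $m>0$. For $x\in\Irr$ and $t$ in its support put $c_x=|G^t|/\dim x$.

Let $A^\vee\in\D_{-a}$ be the Verdier dual of $A$, pulled back by inversion and twisted by $[-2n](-n)$. For objects of total degree $0$ put
\[H^i(A_1,\dots,A_r)=\Hom(A_1*\dots*A_{r-1},A_r^\vee[-i])^*.\]
By Verdier duality this space is invariant under cyclic permutations of the $A_j$. If $A_r\in\Irr$, it is the multiplicity space of $A_r^\vee$ in the $i$-th cohomology of $A_1*\dots*A_{r-1}$.

\subsection{Trace functions}
An \emph{$F^b$-structure} on an object is an isomorphism with its pullback by $F^b$. Each $x\in\Irr_a$ has a canonical $F^a$-structure, in which $t$ acts trivially on the stalk $x_t$. We extend it to the stabilizer of $x$ in $\langle F\rangle$ and call the result \emph{normalized}.

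For $m>0$ let $V_{m,a}$ be the space of $G$-invariant functions on commuting pairs $(s,t)\in GF^m\times GF^a$. In its Hermitian product, each orbit is weighted by the inverse order of its stabilizer. We have $V_{m,0}=\Fun([G],F^m)$. An object $A\in\D_a$ with an $F^m$-structure has the trace function $T_{A,m}(s,t)=\Tr(s^{-1},A_t)$.

For $F^a$-stable $W\in\Irr_m$ put $\chi_W^a(s,t)=\Tr(t,W_s)$. These functions form an orthonormal basis of $V_{m,a}$. If $a\ne0$, so do the $T_{x,m}$ for $F^m$-stable $x\in\Irr_a$. Put $\wh A(W)=\langle T_{A,m},\chi_W^a\rangle$, and $\wh A(W)=0$ if $W$ is not $F^a$-stable. The Grothendieck trace formula and the orthogonality relations give
\begin{equation}\label{e:mult}
\wh{A*B}(W)=c_W\wh A(W)\wh B(W).
\end{equation}
Let $A$ be perverse and pure of weight $0$. Then $\wh{A^\vee}(W)=\ov{\wh A(W)}$ by a theorem of Gabber. For simple $A,B\in\D_0$ of this kind, $\langle T_{A,m},T_{B,m}\rangle=\delta_{A,B}+o(1)$ by Deligne's theorem on weights. See \cite[\S\S1.7, 1.8]{K2} for both facts.

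If $A_r\in\Irr$, then \eqref{e:mult} yields a version of Frobenius's counting formula, with an alternating trace on the left:
\begin{equation}\label{e:frob}
\Tr\big(F^m,H^*(A_1,\dots,A_r)\big)=\sum_{W\in\Irr_m}c_W^{\,r-2}\prod_i\wh A_i(W).
\end{equation}

Let $W\in\Irr_m$ be $F^a$-stable, with $m+a>0$. The inverse double braiding, combined with the structures on $A$ and $W$, is an automorphism $\zeta_{A,W}$ of $A*W$. Then
\begin{equation}\label{e:hopf}
\wh A(W)=\sum_{W'\in\Irr_{m+a}}c_{W'}^{-1}\Tr\big(\zeta_{A,W},H^*(A,W,W'^\vee)\big).
\end{equation}
This is the formula of \cite[Thm.~2.14]{De3} and \cite[Cor.~5.5]{De2}. To see it, multiply the two structures by the twists of $A$ and $W$, obtaining $F^{m+a}$-structures. Then $\zeta_{A,W}$ is the Frobenius $F^{m+a}$ on the multiplicity spaces. The trace function of $A*W$ at $(u,u)$ is the sum of $T_{A,m}(s,t)\ov{\chi^a_W(s,t)}$ over commuting pairs with $ts=u$. Now sum over $u$. In particular,
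\begin{equation}\label{e:link}
\wh A(W)\ne0\ \Longrightarrow\ A*W\ne0 .
\end{equation}

A \emph{power sum} is a sequence $m\mapsto\sum_ia_i\alpha_i^m$ with finitely many terms. Power sums whose bases lie in a given torsion-free group form an integral domain. If all $|\alpha_i|=1$, then all $\alpha_i^m$ tend to $1$ along a suitable sequence of $m$. Every value of such a sum is therefore a limit of later values.

\section{Shintani descent in the general case}\label{s:sh}
For $W\in\Irr_m^F$, Shintani descent is $\Sh_m(W)(t,g)=\Tr(t^{-1},W_{gt^m})$, where $t\in GF$ and $g\in G^t$ \cite[\S3.1]{De2}. From the definitions, $\Sh_m(W)=\sum_{x\in\Irr_1}\wh x(W)\chi_x$.

\begin{lem}\label{l:fin}
Fix $x_1,\dots,x_r\in\Irr$ of total degree $0$, with normalized structures. Then $\prod_i\wh x_i(W)$ takes finitely many values as $m$ and $W\in\Irr_m$ vary.
\end{lem}
\begin{proof}
Let $a_i$ be the degree of $x_i$. The number $\wh x_i(W)$ is a sum of cyclotomic integers divided by orders of subgroups of the groups $G^t$, $t\in GF^{a_i}$. So the product has bounded denominator. Its Galois conjugates are products of inner products of unit vectors, so have modulus at most $1$.

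The product does not depend on the structure chosen on $W$. The values of all the $T_{x_i,m}$ lie in a fixed number field, and the Galois group over this field acts on the product by conjugating $W$. At most $|\Irr_{a_1}|$ elements of $\Irr_m$ are $F^{a_1}$-stable, so the product has bounded degree. Only finitely many algebraic numbers satisfy these three bounds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:3}(i),(ii)]
The orthogonal projector $p_W$ onto the line of $\Sh_m(W)$ has entries $\wh x(W)\ov{\wh y(W)}$ with $x,y\in\Irr_1$. By Lemma~\ref{l:fin}, all the $p_W$ lie in a finite set $\mathcal P$.

Fix $k\ge|\mathcal P|$. Apply \eqref{e:frob} to $k$ elements of $\Irr_1$ and $k$ elements of $\Irr_{-1}$. This shows that the entries of $\sum_{W\in\Irr_m^F}c_W^{2k-2}p_W^{\otimes k}$ are power sums in $m$, whose bases are Weil numbers. The tensors $p^{\otimes k}$, $p\in\mathcal P$, are linearly independent. Hence each sequence
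\begin{equation}\label{e:fp}
f_p(m)=\begin{cases}c_W^{2k-2}&\text{if $p=p_W$ for some $W\in\Irr_m^F$,}\\0&\text{otherwise}\end{cases}
\end{equation}
is such a power sum.

Choose $m_0$ so that the $m_0$-th powers of all the bases generate a torsion-free group, and fix a residue class modulo $m_0$. The $f_p$ which are not identically zero on this class have a nonzero product. So there are at most $|\Irr_1|$ of them. At each $m$ exactly $|\Irr_1|$ of the $f_p$ are nonzero. Thus the same $p$ occur for all $m$ in the class, which proves (i).

For (ii), take a multiple $m$ of $m_0$ and of the exponents of all $G^t$, $t\in GF$, such that $\Q(\mu_m)$ contains the entries of all $p\in\mathcal P$. Let $\sigma$ be the automorphism $\xi\mapsto\xi^{1+m}$ of $\Q(\mu_{m^2})$. Let $g\in G^t$ and $s=gt^m$, so that also $s=g(g^{-1}t)^m$. On $W_s$ we have $t^m=g^{-1}$, hence $t^{m^2}=1$ and $g^{-1}t=t^{1+m}$. Therefore
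\[\Sh_m(W)(g^{-1}t,g)=\sigma\big(\Sh_m(W)(t,g)\big).\]
The left side is the inverse twisting operator applied to $\Sh_m(W)$. As $\sigma$ fixes $p_W$ and every $\chi_x$, the right side is a multiple of $\Sh_m(W)$.
\end{proof}

\section{Betti numbers of Lang local systems}\label{s:betti}
From now on $G$ is affine. We use the following results.
\begin{itemize}
\item For $K\in D^b_c(\A^e)$, let $c(K)$ be the maximum over $j$ of the total compactly supported Betti number of $K$ on a generic $j$-dimensional affine subspace. Then $c(K\otimes K')\ll_e c(K)c(K')$ \cite[Thm.~1.1]{SFFK}.
\item Let $U$ be the complement of a divisor in a smooth proper variety. The Betti numbers of a local system on $U$ are at most its rank times a polynomial, depending only on the variety and the divisor, in its largest generic logarithmic conductor along the boundary \cite[Thm.~1]{HT}.
\item A closed subset of $\A^j$ defined by $r$ equations of degree at most $d$ has $|\chi_c|\ll_{j,r}d^j$ \cite{AdS}.
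\item (Weak Lefschetz.) Let $K\in{}^pD^{\le0}(\A^e)$ in the usual normalization, and let $H$ be a generic hyperplane. Then $K|_H[-1]\in{}^pD^{\le0}$, and $H^{i-2}_c(H,K)\to H^i_c(\A^e,K)$ is onto for $i\ge1$.
\end{itemize}

\begin{prop}\label{p:betti}
Fix $A\in D^b_c(G)$ and identify $GF^m$ with $G$. Uniformly in $m$ and $W\in\Irr_m$:\\
(a) $\sum_ih_c^i(G,A\otimes W)\ll\dim W$;\\
(b) if $A$ is perverse in our normalization, $\sum_{W\in\Irr_m}\dim W\cdot h^i_c(G,A\otimes W)\ll q^{m(2n-i)}$.
\end{prop}
\begin{proof}
Embed $G$ in a general linear group over $\mathbb F_q$. By the Bruhat decomposition, $G$ is a finite disjoint union of locally closed cells $X\cong\A^r\times\mathbb G_m^{e-r}\subset\A^e$ with $e\le n$. Each orbit in $GF^m$ is the image of a finite \'etale map $\pi(h)=h^{-1}t_0F^m(h)$, with $t_0$ in a fixed finite set. We have $\pi_*\ov\Q_\ell=\bigoplus W^{\oplus\dim W}$, the sum over the $W$ supported on that orbit.

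(a) It suffices to show $c(W|_X)\ll\dim W$, where we extend by zero. By \cite{HT} and duality, it is enough to bound the logarithmic conductors of $W$ on a generic linear section of $X$ independently of $W$.

Work over the complete local field at the generic point of a boundary divisor, with uniformizer $\varpi$ and $\val\varpi=1$. Put $Q=q^m$. The sheaf $W$ is trivialized by the solutions $h$ of $F^m(h)=t_0^{-1}hy$, where $y$ is the tautological point. The entries of $h$ satisfy a system $v^{(Q)}=Bv$, in which $v^{(Q)}$ is the coordinatewise $Q$-th power. The matrices $B^{\pm1}$ have poles of order at most $c$, with $c$ independent of $m$.

After the tame extension by $\varpi^{1/(Q-1)}$, rescaling $v$ replaces $B$ by the integral matrix $B'=\varpi^cB$. The system then defines a finite flat algebra. If $\val b\ge4c+1$, the map $v\mapsto B'^{-1}(v^{(Q)}-b)$ is a contraction of the polydisc $\val v\ge2c+1$. Its fixed point solves $v^{(Q)}-B'v=b$, analytically in $b$. So the tubular neighbourhood $\val(v^{(Q)}-B'v)\ge4c+1$ is a disjoint union of polydiscs, one for each solution of the system. By the definition in \cite{AbS}, the ramification is bounded by $4c+1$ in our normalization of $\val$. The logarithmic conductor is at most the conductor, and it scales by the ramification index in a tame extension. Hence it is at most $4c+1$.

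(b) We must bound $h^i_c(X,\pi^*A)$. If $i>n$, apply weak Lefschetz $i-n$ times to the extension by zero of $\pi^*A[n]|_X$. For every $i$ we are reduced to showing
\[\textstyle\sum_kh_c^k(Y,\pi^*A)\ll q^{mj}\]
uniformly for $Y=X\cap\Lambda$, where $\Lambda\subset\A^e$ is an affine subspace of dimension $j\le2n-i$.

The map $\pi|_Y$ is given by rational functions of degree $O(q^m)$. Let $\Gamma$ be its graph in a fixed affine space. Our cohomology is that of $(\ov\Q_\ell)_\Gamma\otimes\mathrm{pr}^*A$, so by \cite{SFFK} it suffices to show $c((\ov\Q_\ell)_\Gamma)\ll q^{mj}$. A generic linear section of $\Gamma$ is smooth and affine. It is isomorphic to the difference of two closed subsets of $\A^j$, each defined by boundedly many equations of degree $O(q^m)$. So its Euler characteristic is $O(q^{mj})$. As in \cite{K1}, Artin vanishing and weak Lefschetz bound its Betti numbers by the Euler characteristics of the successive generic sections.
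\end{proof}

\begin{cor}\label{c:betti}
Fix a perverse $A\in\D_a$, and let $m$ be large and $W\in\Irr_m$. Then $A*W$ has bounded length. If $W'\in\Irr_{m+a}$ occurs in $H^i(A*W)$, then $c_{W'}\asymp c_W$ and $q^{mi/2}\ll c_W$.
\end{cor}
\begin{proof}
Every orbit in $GF^{m+a}$ contains a point $t_0F^{m+a}$ with $t_0$ in a fixed finite set. The stalk of $A*W$ there is $R\Gamma_c(G,A'\otimes W)$, where $A'$ is one of finitely many perverse transforms of $A$. By (a), $\dim W'\ll\dim W$. By cyclic symmetry $W^\vee$ occurs in $W'^\vee*A$, and pulling back by inversion gives $\dim W\ll\dim W'$ in the same way. The bound on the length now follows from (a). By (b), $\dim W\dim W'\ll q^{m(2n-i)}$. Finally $|G^t|\asymp q^{mn}$ for $t\in GF^m$.
\end{proof}

\section{$\LL$-packets of irreducible characters}\label{s:L}
\subsection{A vanishing theorem}
For $W\in\Irr_m$ put $e(W)=2\log c_W/\log q^m$.

\begin{thm}\label{t:van}
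To each $x\in\Irr_a$ there is attached an integer $w(x)=w(x^\vee)$ such that:\\
(i) there are $W_m\in\Irr_m$, for $a\mid m$, with $|\wh x(W_m)|\gg1$, $c_{W_m}\ll q^{mw(x)/2}$ and $e(W_m)\to w(x)$;\\
(ii) if $y\in\Irr$ occurs in some $A*x$, or if $x*y\ne0$, then $w(y)=w(x)$;\\
(iii) if $A$ is perverse, $A*x$ and $x*A$ lie in ${}^p\D^{\le w(x)}$.
\end{thm}
\begin{proof}
Fix perverse objects $B_1,\dots,B_r$ and a sequence $W_m\in\Irr_m$ with $m\to\infty$. Apply Corollary~\ref{c:betti} $r$ times. For infinitely many $m$,
\begin{equation}\label{e:chain}
B_1*\dots*B_r*W_m\in\D^{\le r\lfloor e\rfloor},\qquad e=\liminf e(W_m).
\end{equation}

Let $a\mid m$. The vector $(\wh x(W))_W$ has norm $1$ and at most $|\Irr_a|$ nonzero entries, so we can choose $W_m$ with $|\wh x(W_m)|\gg1$. By \eqref{e:link}, $x*W_m\neq0$. By \eqref{e:frob}, the trace of $F^m$ on $H^*(x,x^\vee,x,x^\vee)$ is $\sum_Wc_W^2|\wh x(W)|^4>0$. Define $2w(x)$ to be the top degree of this space, and write $w=w(x)$. The weights in degree $i$ are at most $i$, so $c_{W_m}\ll q^{mw/2}$.

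The object $x[-2kw]$ is a summand of $(x*x^\vee)^{*k}*x$. Consider any sequence $W_m$ with $x*W_m\ne0$. This convolution lies in non-negative degrees, so \eqref{e:chain} gives $2kw\le(2k+1)\lfloor e\rfloor$ for all $k$. Hence
\begin{equation}\label{e:low}
w(x)\le\lfloor\liminf e(W_m)\rfloor\quad\text{whenever }x*W_m\ne0\text{ for all }m.
\end{equation}
Applied to the chosen sequence, this shows that $w$ is an integer and proves (i).

Suppose $y$ occurs in $A*x$. The sequence in (i) for $y$ then satisfies $x*W_m\ne0$, so $w(x)\le w(y)$ by \eqref{e:low}. By cyclic symmetry and the braiding, $x^\vee$ occurs in some $A'*y^\vee$, so equality holds. If $x*y\neq0$, then $H^*(A,x,y)\ne0$ for some $A$, so $y^\vee$ occurs in $A*x$. This proves (ii).

For (iii), first let $y\in\Irr$ occur in $H^i(A*x)$. Then $y[-2kw-(k+1)i]$ is a summand of $(A*x*y^\vee)^{*k}*A*x$. Apply \eqref{e:chain} to the sequence in (i) for $y$. We get $2kw+(k+1)i\le(3k+2)w$ for all $k$, so $i\le w$. The braiding gives the same bound for $x*A$.

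It remains to treat $A\in\Irr_{-a}$. Let $P$ be a simple quotient of the top perverse cohomology of $A*x$, in degree $i$. Then $H^i(A,x,P^\vee)\ne0$. So $A^\vee$ occurs in $H^i(x*P^\vee)$, and $i\le w$ by the first case.
\end{proof}

\subsection{Truncated convolution}
Fix $w$, and consider only $x\in\Irr$ with $w(x)=w$. Call a semisimple perverse sheaf \emph{pure} if its constituents have Weil structures of weight $0$ over some finite field. For pure $A,B$, not both of degree $0$, put
\[A\ua B=\gr_w{}^pH^w(A*B),\]
where $\gr$ refers to the weight filtration. By Theorem~\ref{t:van}, this is the top weight quotient of the top perverse cohomology. After a Tate twist it is pure.

Convolution does not increase weights. So Theorem~\ref{t:van} also shows that
\begin{equation}\label{e:top}
(A_1*\dots*A_r)^{\tp}:=\gr_{(r-1)w}{}^pH^{(r-1)w}(A_1*\dots*A_r)
\end{equation}
is canonically the iterated $\ua$-product, for every bracketing in which two objects of degree $0$ are never multiplied. To fix signs in these identifications, we regard pure objects as shifted by $[w](w/2)$.

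Let $A,B,C$ be simple and pure, of total degree $0$, and not all of degree $0$. Put $N(A,B,C)=\dim\gr_wH^w(A,B,C)$. This is the multiplicity of $C^\vee$ in $A\ua B$. It equals $\limsup q^{-mw/2}|\Tr(F^m,H^*(A,B,C))|$, taken over the multiples $m$ of a suitable integer. Hence \eqref{e:frob} and cyclic symmetry give
\begin{equation}\label{e:sym}
N(A,B,C)=N(B,C,A)=N(C^\vee,B^\vee,A^\vee).
\end{equation}

\begin{prop}\label{p:pack}
On $\Irr$, the conditions $x*y\ne0$ and $x\ua y\ne0$ are equivalent, and they define an equivalence relation. Each class contains $x^\vee$ along with $x$. It also contains all constituents of $A*x$, when this has nonzero degree.
\end{prop}
\begin{proof}
Write $x\approx y$ if $x\ua y\ne0$. By \eqref{e:sym}, the multiplicity of $x$ in $(x*y*y^\vee)^\tp$ is $\sum_AN(x,y,A)^2$. By \eqref{e:frob} it also equals
\[\limsup_m\ q^{-mw}\sum_Wc_W^2|\wh x(W)|^2|\wh y(W)|^2.\]
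So $\approx$ is symmetric and is unaffected by replacing $y$ with $y^\vee$. It is reflexive by Theorem~\ref{t:van}(i), since weights are integers.

If $x\approx y\approx z$, then $y$ occurs in $(y\ua x^\vee)\ua x$. So $y\ua z$ is a nonzero summand of $y\ua(x^\vee\ua(x\ua z))$, and $x\approx z$. By \eqref{e:sym}, the constituents of $x\ua y$ of nonzero degree are equivalent to $x$. In particular each class contains elements of arbitrarily large degree.

Suppose that $x*y\ne0$ but $x\not\approx y$. We may assume that $x*y$ has nonzero degree. Indeed, if $y'$ occurs in $y\ua y$, then $y$ occurs in $y'*y^\vee$, so we may replace $y$ by $y'$. Thus there is a \emph{mixed} triple $(x,y,z)$ in $\Irr$: one with $H^*(x,y,z)\ne0$ whose members are not all equivalent.

Let $\nu$ be the largest value of degree plus weight in $H^*(x,y,z)$, over all mixed triples with the given $w$. Then $\nu<2w$. Take a triple attaining $\nu$, and rotate it so that $z$ is equivalent to neither $x$ nor $y$. Choose $u\approx z$ of large degree and a constituent $v$ of $z^\vee\ua u$. Then $v$ occurs in $(x*y)*u$ with degree plus weight $\nu+2w$. In $x*(y*u)$ it arises from two triples $(y,u,u'^\vee)$ and $(x,u',v^\vee)$, and both are mixed. Hence $\nu+2w\le2\nu$, a contradiction.

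Finally, if $y$ occurs in $A*x$, then $x*y^\vee\neq0$ by cyclic symmetry.
\end{proof}

We call the classes $L\subset\Irr$ \emph{packets}, and put $L_a=L\cap\Irr_a$. By \eqref{e:link}, if $x\in L$, $W\in\Irr_m$ and $\wh x(W)\ne0$, then $W\in L$. Thus Shintani descent respects packets.

\section{The modular category and character sheaves of a packet}\label{s:M}
\begin{defn}
Let $\CS_L$ be the set of simple constituents of the objects $x\ua y$, where $x,y\in L$ have opposite degrees. Put $\CS(G)=\bigcup_L\CS_L$.
\end{defn}

By \eqref{e:sym}, $\CS_L$ is stable under $\vee$, and a simple pure $P\in\D_0$ lies in $\CS_L$ if and only if $P\ua z\ne0$ for some $z\in L$. In that case $P\ua z'\ne0$ for every $z'\in L$. To see this, we may assume that $z,z'$ have different degrees; then $z$ occurs in some $z'\ua z''$. It follows that, for fixed $z\in L_a$, each $P\in\CS_L$ occurs in some $z'\ua z^\vee$ with $z'\in L_a$. So $\CS_L$ is finite.

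If $P$ occurs in $x\ua y$ and $z\notin L$, then $H^{w(z)}(P*z)$ is a quotient of a cohomology object of $x*y*z=0$. So the sets $\CS_L$ are disjoint. The criterion $P\ua z\neq0$ shows that they do not change when $F$ is replaced by a power. Any two Frobenius maps have a common power, so they do not depend on $F$.

The degrees of the elements of $L$, together with $0$, form a subgroup $d\Z$, and $L$ is $F^d$-stable. In this section we replace $F$ by $F^d$. Let $\M_a$ be the category of direct sums of elements of $L_a$ if $a\neq 0$, and of $\CS_L$ if $a=0$. Put $\M=\bigoplus_a\M_a$ and $\M_L=\M_0$.

\begin{prop}\label{p:cat}
The product $\ua$ extends to $\M_0\times\M_0$, making $\M$ a rigid braided $\Z$-crossed monoidal category with simple unit. In particular $\M_L$ is a braided fusion category and each $\M_a$ is an invertible module category over it.
\end{prop}
\begin{proof}
\emph{The product.} For a non-empty word $\omega=(x_1,\dots,x_r)$ in $L$, put $[\omega]=(x_1*\dots*x_r)^\tp\in\M$. Form the category of words with $\Hom(\omega,\omega')=\Hom([\omega],[\omega'])$. Its additive idempotent completion is $\M$.

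Concatenation is an associative product on words. For a morphism $f$ and a letter $x$, put $f\otimes x=f\ua x$ and $x\otimes f=x\ua f$. By \eqref{e:top} these two operations commute. Iterating them defines $f\otimes\omega'$ and $\omega\otimes g$.

We must check the interchange law between $f\otimes\omega'$ and $\omega\otimes g$. Let $z\in L$ have large degree. The functor $-\ua z$ is faithful, so we may apply it first. By \eqref{e:top}, the two morphisms then become $f\ua([\omega']\ua z)$ and $[\omega]\ua(g\ua z)$. These commute, because $\ua$ is a bifunctor when its second argument has nonzero degree.

The crossed braiding of $\bigoplus\D_a$ induces one on words, satisfying the hexagon axioms. By these axioms it suffices to check its naturality against a single letter, and there it follows from naturality in $\bigoplus\D_a$. So $\M$ has an associative product and a crossed braiding. Products of nonzero objects are nonzero. The construction on $\M_0$ is unchanged if we use only letters whose degrees are divisible by a given integer.

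\emph{The unit.} Let $P,Q\in\CS_L$, with $Q$ occurring in $x\ua y$. Since $P^\vee\ua x\ne0$, \eqref{e:sym} shows that $x$ occurs in some $P\ua x'$. Hence $Q$ occurs in $P\ua(x'\ua y)$. Proposition~\ref{p:unit} therefore gives $\un\in\M_0$ with $\un\ua X\cong X$ for $X\in\M_0$.

On the Grothendieck group of $\M_a$, the object $\un$ acts by an idempotent matrix of non-negative integers. It has no zero column, and by \eqref{e:sym} no zero row. Such a matrix is the identity. So $\un\ua-$ and $-\ua\un$ are equivalences and $\un\ua\un\cong\un$, which means that $\un$ is a unit object. It is simple because products of nonzero objects are nonzero.

\emph{Rigidity.} Consider an idempotent complete linear braided category with finite-dimensional Hom spaces and $\operatorname{End}\un=\mathbb C$. By \cite[Thm.~1.1]{EP}, an indecomposable object $X$ is rigid if $\un$ is a summand of some $Y\otimes X$ and $\dim\operatorname{End}(X^{\otimes k})<k!$ for some $k$.

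Let $x\in L_a$. We apply this to $x$ in the $F^a$-equivariantization of $\bigoplus_j\M_{ja}$, which is braided. By \eqref{e:sym}, $\un$ occurs exactly once in $x^\vee\ua x$. It is an equivariant summand after rescaling the structure on $x^\vee$. The length of $x^{\ua k}$ is at most that of $(x\ua x^\vee)^{\ua k}$. The latter grows at most exponentially, since $\CS_L$ is finite. So $x$ is rigid. Every simple object of $\M_0$ is a summand of some $x\ua y$, hence is rigid too. The invertibility of $\M_a$ is \cite[Thm.~6.1]{ENO2}, whose proof does not use finiteness of the grading group.
\end{proof}

The group of invertible bimodule categories over a fusion category is finite \cite[Thm.~4.15]{ENO2}. Hence some $L_b$, $b>0$, contains an invertible object $z_0$.

Now return to the original $F$, and suppose that $L$ is $F$-stable. As $F^b$ fixes $\Irr_b$, the objects $F^i(z_0)$, $0\le i<b$, commute up to isomorphism. Their product is an \emph{$F$-stable invertible object} $z\in L_N$, with $N=b^2$. Since $\Sh_N(z)\ne0$, we get $L_1\neq\emptyset$. Conversely, $L_1\ne\emptyset$ implies that $L$ is $F$-stable. This proves Theorem~\ref{t:2}(i), with $\Irrep_L(G,F)=L_1$.

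\section{The relationship between irreducible characters and character sheaves}\label{s:rel}
Let $L$ be $F$-stable and let $z\in L_N$ be as above. Write $z^j$ for its powers in $\M$. Braiding with $z$ shows that $F^N$ fixes every simple object of $\M$. Let $d_X$ be the Frobenius--Perron dimension of $X$, and put $D=D_L=\sum_{P\in\CS_L}d_P^2$. Then $\sum_{x\in L_a}d_x^2=D$ for all $a\neq0$.

All $F^m$-structures below have weight $0$. Let $\zeta^0_{X,W}$ be the automorphism of $X\ua W$ induced by $\zeta_{X,W}$, after the Tate twists of \S\ref{s:L}. Its eigenvalues have modulus $1$. By the hexagon axioms it is multiplicative in each argument. Put
\[S(X,W)=\sum_{W'}d_{W'}\Tr\big(\zeta^0_{X,W},\Hom(W',X\ua W)\big).\]
Once $\M_L$ is known to be modular with positive spherical structure, $(S(C,x))_{C\in\CS_L^F,\,x\in L_1}$ is its crossed S-matrix \cite{De1,De4}. Its rows are defined up to scalars of modulus $1$.

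\subsection{The crossed S-matrix}
\begin{prop}\label{p:asy}
Let $m\to\infty$ and $W\in L_m$. Then $v_W:=q^{mw/2}/c_W=d_W/\sqrt D+o(1)$. For a fixed simple $X\in\M_a$, $a\geq0$, and whenever $X$ is $F^m$-stable and $W$ is $F^a$-stable,
\begin{equation}\label{e:asy}
\wh X(W)=(-1)^wS(X,W)/\sqrt D+o(1).
\end{equation}
\end{prop}
\begin{proof}
Let $W_m$ be as in Theorem~\ref{t:van}(i) for an element of $L_1$. Each $W\in L_m$ occurs in $P\ua W_m$ for some $P\in\CS_L$. So Corollary~\ref{c:betti} gives $v_W\asymp1$. In \eqref{e:hopf} the total multiplicity is bounded, and the terms of weight less than $w$ are $O(q^{-m/2})$. Thus
\begin{equation}\label{e:pre}
\wh X(W)=(-1)^w\sum_{W'}v_{W'}\Tr\big(\zeta^0_{X,W},\Hom(W',X\ua W)\big)+o(1).
\end{equation}
It remains to find $v$.

Take $m=jN$ and $Z=z^j$. For each simple $X$ of degree in $[0,N]$, rescale the $F^m$-structure so that the scalar $\zeta^0_{X,Z}$ is $1$. Then $\wh X(Z)=(-1)^wv_{X\ua Z}+o(1)$. Let $P\in\CS_L$ and $x,x'\in L_a$ with $1\le a\le N$. By multiplicativity of $\zeta^0$, Frobenius acts on $\gr_wH^w(P,x,x'^\vee)$ as $q^{mw/2}$. So \eqref{e:mult} gives
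\[v_{P\ua Z}\,v_{x\ua Z}=v_Z\sum_{x'}N(P,x,x'^\vee)\,v_{x'\ua Z}+o(1).\]
Also $\sum_{x\in L_a}|\wh x(Z)|^2=1$. Hence every limit point of $(v_{x\ua Z})_{x\in L_a}$ is a positive unit eigenvector of all the $P$. By the Perron--Frobenius theorem it is $(d_x/\sqrt D)_x$. Every element of $L$ of large degree has the form $x\ua z^j$, and this completes the proof.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{t:1}, \ref{t:2}(ii),(iii) and \ref{t:3}(iii)]
The $F$-stable elements of $L_{jN}$ are the objects $C\ua z^j$ with $C\in\CS_L^F$. For $x\in L_1$ we have $S(x,C\ua z^j)=S(C,x)\epsilon_x^j$, where $\epsilon_x$ is the scalar $\zeta^0_{x,z}$. Let $j\to\infty$ in such a way that $m_0\mid j$ and all $\epsilon_x^j\to1$. By \eqref{e:asy}, suitable unit multiples of $\Sh_{jN}(C\ua z^j)$ tend to $\ff_C$. Their lines lie in a finite set, so for large $j$ in our sequence
\begin{equation}\label{e:sh}
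\Sh_{jN}(C\ua z^j)=\lambda\,\ff_C,\qquad|\lambda|=1 .
\end{equation}
So the $\ff_C$ are the almost characters lying in the span of $L_1$, and they form an orthonormal basis of this span.

Apply this to $F^N$. As $S(C,C'\ua z)$ is $S(C,C')$ times a scalar depending only on $C$, the matrix $(S(C,C'))_{C,C'\in\CS_L}$ is invertible.

Next we show $D\in\Z$. Choose $p\in\mathcal P$ equal to $p_{z^j}$ for infinitely many multiples $j$ of $m_0$. Consider the integer-valued power sum $f_p$ of \eqref{e:fp} on the multiples of $m_0$. By Proposition~\ref{p:asy}, $f_p(m)/q^{m(k-1)w}$ is within $o(1)$ of the finite set of numbers $(D/d_W^2)^{k-1}$. It is within $o(1)$ of $D^{k-1}$ infinitely often. Let $g(m)$ be its part with bases of modulus $1$. Galois automorphisms preserve the weights of Weil numbers, so $g(m)\in\Q$. Each value of $g$ is a limit of later values, so $g$ takes values in that finite set, and it takes the value $D^{k-1}$. This holds for all large $k$. Hence the algebraic integer $D$ is rational.

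By \cite[Props.~8.23, 8.24]{ENO1}, $\M_L$ now has a positive spherical structure. We have shown that its S-matrix is invertible, so it is modular. Every packet is stable under some Frobenius map. This proves Theorem~\ref{t:1}, whose part (iii) is transport of structure, and Theorems~\ref{t:2}(ii) and~\ref{t:3}(iii).

By \eqref{e:asy}, the projection of $T_{C,m}$ to the span of $L_m$ is $\ff_{C,m}+o(1)$. As $\|\ff_{C,m}\|=1$ and $\|T_{C,m}\|\to1$, Theorem~\ref{t:2}(iii) follows.
\end{proof}

\subsection{Almost characters as trace functions}
We use the Hadamard quotient theorem \cite{vdP}: if the quotient of two power sums takes its values in a finitely generated subring of $\mathbb C$, then it is a linear recurrence sequence. On progressions where the bases generate a torsion-free group, it is then a power sum.

\begin{proof}[Proof of Theorem~\ref{t:2}(iv)]
Give $z$ its normalized structure and put $y=C\ua z^2$. After rescaling the Weil structure of $C$, we may assume that the induced structure on $y$ is normalized.

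\emph{Step 1: an exact formula for large $m$.} By \eqref{e:asy} and multiplicativity, for $W\in L_m$,
\[\wh y(W)\,\ov{\wh z(W)}^{\,2}=(-1)^wS(C,W)d_W^2/D^{3/2}+o(1),\qquad|\wh z(W)|^2=d_W^2/D+o(1).\]
The left sides take finitely many values, by Lemma~\ref{l:fin}. Write $W=W_0\ua z^j$ with $W_0$ of degree in $[1,N]$. Then $S(C,W)=S(C,W_0)\eta^j$, where $\eta=\zeta^0_{C,z}$. Some $S(C,W_0)$ is nonzero, so $\eta$ must be a root of unity. Thus the main terms also take finitely many values, and the error terms vanish for large $m$. For such $m$ we obtain
\begin{equation}\label{e:exact}
\ff_{C,m}=\sum_{W\in L_m}\frac{\wh y(W)\,\ov{\wh z(W)}}{\wh z(W)}\,\chi_W ,
\end{equation}
with coefficients in a finite set of algebraic numbers.

Let $Y_m$ be the solution of $Y_m*T_{z,m}=T_{y,m}$ in the span of $L_N$. By \eqref{e:mult}, the right side of \eqref{e:exact} is $Y_m*T_{z^\vee,m}$. On each residue class of $m$ modulo $N$, Cramer's rule gives power sums $\Delta,e_x$ with
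\begin{equation}\label{e:cramer}
\Delta(m)\,Y_m*T_{z^\vee,m}=\sum_{x\in L_N}e_x(m)\,T_{x*z^\vee,m}.
\end{equation}
This holds, with $\Delta(m)\neq0$, whenever $\wh z(W)\neq0$ for all $W\in L_m$.

\emph{Step 2: a series.} Grade the Grothendieck groups of Weil complexes by the weights of simple perverse sheaves. On the part of $\D_N$ generated by $L_N$, convolution with $z$ raises weights by at most $w$. Its leading term is the equivalence $-\ua z$, up to sign and twist. So $Y*z=y$ has a unique solution $Y=\sum_{j\le-w}Y^{(j)}$ as a formal series.

Put $\wt C=Y*z^\vee=\sum_{j\le0}C_j$, with $C_j$ of weight $j$. Only finitely many geometric simple objects occur in the $C_j$, and the multiplicities grow at most exponentially in $|j|$. So for large $m$ the series $T_{\wt C,m}$ converges, and its sum is $\ff_{C,m}$. Theorem~\ref{t:2}(iii) then forces $C_0=C$.

\emph{Step 3: the series is finite.} Fix a commuting pair $(s,g)\in GF^m\times G$ with $m$ large, and let $u(k)=\ff_{C,mk}(s^k,g)$. By \eqref{e:cramer}, on each residue class modulo $N$ it is a quotient of power sums, with values in a number field. By \eqref{e:exact} its denominators are bounded. So $u$ is a power sum on suitable progressions.

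On progressions where the bases generate a torsion-free group, lowest weights add under multiplication. By \eqref{e:cramer}, the weights in $u$ are therefore at least $-J$, for a constant $J$ independent of $(s,g)$. Expansions by weight are unique. Hence, at every point, the part of $\sum_jT_{C_j}$ of any weight less than $-J$ vanishes.

Suppose that some geometric simple objects occur in infinitely many $C_j$. Let $\delta$ be the largest dimension of their supports. Remove a closed subset of smaller dimension from the union of these supports. We get a smooth, $G$- and $F$-stable set $U$ on which each such object is zero or a shifted local system. For $j\ll0$, the stalks of $C_j$ on $U$ have weight $j+n-\delta$, and no other term of the series contributes to that weight. So $C_j$ has zero trace functions on $U$. By Chebotarev's theorem, none of these objects with support of dimension $\delta$ occurs in $C_j$. This is a contradiction, so $\wt C$ is a finite sum.

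\emph{Step 4: all $m$.} Replace $Y_m*T_{z^\vee,m}$ by $T_{\wt C,m}$ in \eqref{e:cramer}. The resulting identity holds for large $m$. Evaluating at $(s^k,g)$ for $k\equiv1\pmod N$ gives an identity of power sums, so it holds for all $m$. Thus $T_{\wt C,m}$ equals the right side of \eqref{e:exact} whenever no $\wh z(W)$ vanishes.

The class $\wt C$ is determined by its trace functions for large $m$, so it does not depend on $z$. Given $m$, we may therefore replace $z$ by a power for which \eqref{e:sh}, applied to $F^m$, holds for both $z$ and $y$. Then $\wh z(W)=\wh W(z)=\lambda d_W/\sqrt D$ and $\wh y(W)=\wh W(y)=\lambda'S(C,W)/\sqrt D$, with $\lambda,\lambda'$ of modulus $1$ and independent of $W$. The theorem follows.
\end{proof}

\subsection{Reductive groups}
\begin{proof}[Proof of Corollary~\ref{c:red}]
For each $m$, Lusztig's $F^m$-stable character sheaves $A$, with structures of weight $0$, give an orthonormal basis of the class functions \cite[Thm.~25.2]{L1}. By \cite{L2} this holds in all characteristics. Let $C\in\CS_L^F$. If $\langle\ff_{C,m},T_{A,m}\rangle\neq0$, then $A*W\ne0$ for some $W\in L$, by \eqref{e:link}. As $W$ occurs in some $z*W'$, we get $A*z\ne0$.

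We claim that only finitely many $A$ satisfy $A*z\neq0$. Let $B$ be a Borel subgroup. Up to shift, $A$ is a summand of the conjugation average over $G/B$ of a complex which is equivariant under right translation by $B$, against a Kummer local system $\mathcal L$ on $B$. Finitely many $A$ arise from each $\mathcal L$, and $A*z\neq0$ implies $\mathcal L*z\ne0$.

The stalk of $\mathcal L*z$ at $t\in GF^N$ is $R\Gamma_c(B,\mathcal L_b\otimes z_{b^{-1}t})$. A maximal torus in $B\cap t^{-1}Bt$ acts on $B$ by $b\mapsto(tht^{-1})bh^{-1}$, and the factor $z_{b^{-1}t}$ is equivariant for this action. So the stalk vanishes unless $\mathcal L$ is fixed by $F^N$ composed with an element of the Weyl group. This leaves finitely many $\mathcal L$, and proves the claim.

For large $m$, the trace functions of finitely many distinct simple perverse sheaves are linearly independent. So all constituents of $\wt C$ are among these $A$. Write $T_{\wt C,m}=\sum_Aa_A(m)T_{A,m}$. On suitable progressions the $a_A$ are power sums, and $\sum_A|a_A(m)|^2=1$. If $j<0$ were the lowest weight in $\wt C$, the part of weight $2j$ of this sum would vanish. But that part is the sum of the squared moduli of the weight $j$ parts of the $a_A$. Hence $\wt C=C$, and $C$ is one of Lusztig's sheaves. Comparing the two orthonormal bases, for all powers of $F$, shows that every one of his sheaves arises.
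\end{proof}

\subsection{An example}\label{s:ex}
Let $G=\mathbb G_m\ltimes\mathbb G_a$. The representations of $G(\mathbb F_{q^m})$ of dimension $q^m-1$ have $c_W=q^m$. They lie in one packet $L$, with $w=2$ and $\M_L\cong\mathrm{Vec}$. The linear characters lie in packets with $w=4$. The almost character of $L$ over $\mathbb F_{q^m}$ is $q^m\delta_1-1_{\mathbb G_a}$. Thus
\[C=\delta_1[-2](-1),\qquad\wt C=C-(\ov\Q_\ell)_{\mathbb G_a}.\]
Trace functions determine the class of a Weil complex. So no simple perverse sheaf has these almost characters as its trace functions for all $m$.

\appendix
\section{Appendix: Units in braided semigroupal categories}\label{a:unit}
Step 1 below adapts the argument by which a finite-dimensional solution of the pentagon equation yields a unital algebra; see \cite{BaS,Da}.

\begin{prop}\label{p:unit}
Let $\mathscr S\ne0$ be a semisimple $\mathbb C$-linear category with finitely many simple objects. Suppose it has a bilinear associative product $\otimes$ and a braiding $c$, with no unit assumed. Suppose that for all simple $X,Y$, the object $Y$ occurs in some $X\otimes Z$. Then there is an object $\un$ with a natural isomorphism $\un\otimes X\cong X$.
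\end{prop}
\begin{proof}
The Grothendieck ring is commutative. The Perron--Frobenius theorem gives a positive character $d$ and a positive combination $R$ of all the simple classes with $[X]R=d(X)R$. In particular products of nonzero objects are nonzero. We need the following fact.

$(*)$ \emph{Let $T$ be an additive endofunctor. If $[T(X\otimes Y)]\le[T(X)][Y]$ for all $X,Y$, or if $\ge$ holds for all $X,Y$, then equality always holds.}

Indeed, the two sides have the same value under $d$ when $X=Y=R$.

\emph{Step 1. There are $Z\in\mathscr S$ and natural maps $\alpha_X:X\to Z\otimes X$, $\beta_X:Z\otimes X\to X$ with}
\begin{equation}\label{e:ab}
(\beta_X\otimes Y)\,\alpha_{X\otimes Y}=\mathrm{id}_{X\otimes Y}.
\end{equation}
Let $V=\bigoplus\Hom(u,x\otimes y)$, summed over simple $u,x,y$. Let $p_{x,u}$ be the projector onto the summands with given $x,u$. Let $J\subset\operatorname{End}V$ be spanned by the operators
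\[\Hom(u,x\otimes y)\to\Hom(u',x'\otimes y),\qquad b\mapsto(\beta\otimes y)(Z\otimes b)\alpha,\]
which act for all $y$ at once. Here $Z$ is any object, $\alpha:u'\to Z\otimes u$ and $\beta:Z\otimes x\to x'$. By associativity $J$ is closed under composition. It is an ideal in the unital algebra $J^+$ spanned by $J$ and the $p_{x,u}$.

Suppose $J\ne J^+$. As $V$ is faithful, there are $J^+$-submodules $V_2\subsetneq V_1$ of the part of $V$ with some fixed $y$, such that $JV_1\subset V_2$. They define subfunctors $T_2\subsetneq T_1$ of $-\otimes y$. Stability under $J$ says that $Z\otimes T_i(X)\subset T_i(Z\otimes X)$, and equality holds by $(*)$. But $JV_1\subset V_2$ gives $Z\otimes T_1(X)\subset T_2(Z\otimes X)=Z\otimes T_2(X)$. So $T_1=T_2$, a contradiction.

Thus the identity of $V$ is a sum of such operators, which we may take to have $u'=u$ and $x'=x$. Taking the direct sum of their objects $Z$ gives \eqref{e:ab}.

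\emph{Step 2. A module functor.} Let $T(X)\subset Z\otimes X$ be the intersection of the kernels of all maps $\phi$ out of $Z\otimes X$ with $(\phi\otimes Y)\alpha_{X\otimes Y}=0$ for every $Y$. Then $T$ is a subfunctor of $Z\otimes-$, and $T(X\otimes Y)\subset T(X)\otimes Y$. By $(*)$ this inclusion is an equality.

By \eqref{e:ab}, $\beta_{X\otimes Y}-\beta_X\otimes Y$ is one of the maps $\phi$, so it vanishes on $T(X\otimes Y)$. Also $\alpha_{X\otimes Y}$ lands in $T(X)\otimes Y$, so $\beta_X:T(X)\to X$ is onto.

\emph{Step 3. Descent.} The hexagon axiom and naturality of $T$ under $c$ show that $c_{X,Z}\otimes Y$ maps $X\otimes T(Y)$ onto $T(X)\otimes Y$. Inside $Z\otimes Z\otimes X$ we therefore have
\[T(T(X))=T(Z\otimes X)\cap(Z\otimes T(X))=Q\otimes X,\qquad Q=T(Z)\cap c_{Z,Z}^{-1}T(Z).\]
The maps $\pi_X=\beta_X\beta_{T(X)}:Q\otimes X\to X$ are natural and onto, and $\pi_{X\otimes Y}=\pi_X\otimes Y$. The hexagon axiom again gives $Q\otimes\pi_X=(\pi_Qc_{Q,Q})\otimes X$.

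Let $\un$ be the cokernel of $\pi_Q-\pi_Qc_{Q,Q}:Q\otimes Q\to Q$. Then $\un\otimes X$ is the coequalizer of $\pi_{Q\otimes X}$ and $Q\otimes\pi_X$. If $\sigma$ is a section of $\pi_X$, then $(Q\otimes\pi_X)(Q\otimes\sigma)=\mathrm{id}$ and $\pi_{Q\otimes X}(Q\otimes\sigma)=\sigma\pi_X$. So this coequalizer is $\pi_X:Q\otimes X\to X$.
\end{proof}

\end{document}
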